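\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,parskip}
\usepackage[top=2.5cm,bottom=2.5cm,left=2.75cm,right=2.75cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\N}{\mathbb N}\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}\newcommand{\cS}{\mathcal S}\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}\newcommand{\cN}{\mathcal N}\newcommand{\sF}{\mathscr F}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\real}{Re}\DeclareMathOperator{\imag}{Im}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\hgt}{ht}

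\begin{document}
\title[Hurwitz continued fractions on circles]{Hurwitz continued fractions on circles:\\ an exact Khintchine theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every circle or line in the complex plane and every monotone approximation function, we determine how well almost every point is approximated by Gaussian rationals. No Diophantine condition is imposed. The answer is an explicit series built from the rational circles that best approximate the given one. We deduce that the Khintchine and Borel--Bernstein laws of the plane are inherited by an irrational circle unless it is exponentially well approximable by rational circles, and we find the sharp exponent. We also compute the almost sure growth exponent of the Hurwitz partial quotients on every irrational circle. It takes all values between $1/2$ and $1$.
\end{abstract}
\maketitle

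\section{Introduction}

The partial quotients of a regular continued fraction $[a_0;a_1,a_2,\ldots]$ record how well a real number is approximated by rationals. Their typical size is classical. By the Borel--Bernstein theorem, the set where $a_n\ge\Psi(n)$ infinitely often is null or full according as $\sum\Psi(n)^{-1}$ converges or diverges. Khintchine's theorem is the corresponding statement on rational approximation.

Hurwitz \cite{Hur} expanded each $z\in\C\setminus\Q(i)$ as a continued fraction $[a_0;a_1,a_2,\ldots]_\C$ by repeatedly taking nearest Gaussian integers. Both theorems have versions in the plane. Let $\psi:[1,\infty)\to(0,\infty)$ be non-increasing and tend to $0$. Call $z$ \emph{$\psi$-approximable} if $|q|\,|qz-p|\le\psi(|q|^2)$ for infinitely many coprime $p,q\in\Z[i]$. Let $\Psi>0$ be non-decreasing and unbounded. Then, for planar measure \cite{Sul,Nog,BGH}:
\begin{enumerate}
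\item[(K)] the set of $\psi$-approximable numbers is null or full according as $\sum\psi(2^n)^2$ converges or diverges;
\item[(B)] the set where $|a_n|\ge\Psi(n)$ infinitely often is null or full according as $\sum\Psi(n)^{-2}$ converges or diverges.
\end{enumerate}

What sets the complex theory apart is that these laws fail on entire circles. Following examples of Hensley, Bosma and Gruenewald \cite{BG} showed that all points of circles such as $|z|^2=3$ have bounded partial quotients. In this way they found algebraic numbers of large degree with bounded expansions; see also Hines \cite{Hin}. Rational circles are also behind the irregular sequences studied by Garc\'ia-Ramos, Gonz\'alez Robert and Hussain \cite{GGH}, whose transcendental numbers lie on the line $\real(z)=-\frac12$.

One would like to know whether rational circles are the only source of such behaviour. For individual algebraic numbers of degree at least $3$ over $\Q(i)$ this is open \cite{Hin}, and we do not settle it. We answer the question completely for almost all points of an arbitrary circle. Lines count as circles throughout, and measure on a circle is arc length.

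We write $f=(A,B,C)\in\R\times\C\times\R$ for the Hermitian form
\[
f(p,q)=A|p|^2+\real(\overline Bp\overline q)+C|q|^2,\qquad \Delta(f):=|B|^2-4AC,
\]
and $\|f\|$ for its Euclidean norm in $\R^4$. Every circle is $\cC=\{z:f(z,1)=0\}$ for some $f$ with $\Delta(f)=1$. Let $\sF$ be the set of primitive vectors $F\in\Z\times\Z[i]\times\Z=\Z^4$ with $\Delta(F)>0$, and put $\widehat F:=F/\sqrt{\Delta(F)}$. The circle is \emph{rational} if $f=\widehat F$ for some $F\in\sF$. For $n\in\N$, choose
\[
F_n\in\sF\ \text{ of least discriminant subject to }\ \|\widehat{F}_n-f\|\le2^{-n},\qquad \Delta_n:=\Delta(F_n).
\]

Each $F\in\sF$ has a weight function. Given $h\in\Z$, the forms $\SL_2(\Z[i])$-equivalent to $F$ with first coefficient $h$ fall into finitely many classes under translation by $\Z[i]$. The circle of each class is a closed curve in $\C/\Z[i]$. Let $\ell_F(h)$ be the sum of their lengths. Let $V(F)$ be the hyperbolic coarea of the stabilizer of $F$ in $\SL_2(\Z[i])$, which is a Fuchsian group. Define
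\[
\omega_F(\delta):=\frac{\delta}{V(F)}\sum_{|h|\le\delta\sqrt{\Delta(F)}}\ell_F(h)\qquad(\delta>0).
\]

\begin{theorem}\label{T1}
Let $\cC$ be any circle, and let $\psi$ be non-increasing and tend to $0$. For almost every $z\in\cC$,
\[
\liminf_{\substack{|q|\to\infty\\ p,q\text{ coprime}}}\frac{|q|\,|qz-p|}{\psi(|q|^2)}
=\inf\Big\{c>0:\ \sum_{n\ge1}\omega_{F_n}\big(c\,\psi(2^n)\big)=\infty\Big\},
\]
where $\inf\varnothing=\infty$.
\end{theorem}

Call $F$ \emph{isotropic} if it vanishes at a non-zero vector of $\Z[i]^2$. On a rational circle, $F_n$ is eventually constant. The series then behaves like $\sum\psi(2^n)$ in the isotropic case, and it is a finite sum otherwise. An irrational circle imitates each of its best approximations in turn.

Circles are the conformal counterpart of affine subspaces, the degenerate case of Diophantine approximation on manifolds. Beresnevich, Bernik, Kleinbock and Margulis \cite[Problem 5]{BBKM} asked for necessary and sufficient conditions for almost all points of an affine subspace to be $\psi$-approximable; see \cite{Kle,Hua} for results on affine subspaces. Theorem \ref{T1} solves the analogous problem for Gaussian rationals. For Kleinian groups, Khintchine theorems and logarithm laws on non-degenerate submanifolds are discussed in \cite{BGSV}.

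Our first application identifies the irrational circles that behave like the plane. Say that $\cC$ is \emph{typical} if (K) holds on $\cC$ for every $\psi$. By Lemma \ref{L:KB}, this is the same as (B) holding on $\cC$ for every $\Psi$. For irrational $\cC$ we have $\Delta_n\to\infty$, and we set
\[
\lambda(\cC):=\limsup_{n\to\infty}\frac{\log n}{\log\Delta_n}.
\]
Thus $\lambda(\cC)$ is the critical exponent $t$ for the inequality $\|\widehat F-f\|\le\exp(-\Delta(F)^t)$.

\begin{theorem}\label{T2}
An irrational circle $\cC$ is typical if $\lambda(\cC)<1$, and it is not typical if $\lambda(\cC)>1$.
\end{theorem}

The threshold lies deep inside the Liouville range. If $x$ is irrational with regular convergents $r_k/s_k$, the line $\real(z)=x$ has
\begin{equation}\label{E:line}
\lambda=\limsup_{k\to\infty}\frac{\log\log s_{k+1}}{2\log s_k}.
\end{equation}
Beyond the threshold, either half of (K) can fail. The lower limit in Theorem \ref{T1} can even be finite and positive, which never happens almost everywhere in the plane.

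The second application is a logarithm law. Let $\lambda_0(\cC)$ be defined like $\lambda(\cC)$, with the upper limit restricted to those $n$ for which $F_n$ is isotropic. Put $\lambda_0(\cC)=0$ if there are finitely many such $n$.

\begin{theorem}\label{T3}
For every irrational circle $\cC$ and almost every $z\in\cC$,
\[
\limsup_{n\to\infty}\frac{\log|a_n(z)|}{\log n}=\max\Big\{\frac12,\ 1-\frac1{2\lambda_0(\cC)}\Big\}.
\]
Every value in $[\frac12,1]$ is attained on some vertical line.
\end{theorem}

The two ends are the exponents of the plane and of the real line. Birkhoff averages do not see these differences: by a theorem of Shi \cite{Shi}, almost every geodesic ray ending on an irrational circle is equidistributed.

The deep input in our proofs is the effective equidistribution theorem of Lindenstrauss, Mohammadi and Wang \cite{LMW}. The passage from equidistribution to Khintchine theorems follows the strategy of \cite{Sul,KM}, used on lines by Chow and Yang \cite{CY}. That forms extremely close to rational ones violate generic counting laws goes back to Sarnak and to Eskin, Margulis and Mozes \cite{EMM}. Our point is that, for a target of size $\delta$, only one closed orbit matters. The transition from that orbit to the whole space takes $O(\log(1/\delta))$ units of time, however late it occurs. The transitions are therefore negligible, and an exact formula results.

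Section \ref{S2} fixes notation. Section \ref{S3} collects facts on continued fractions and estimates the weights. In Section \ref{S4} we derive Theorem \ref{T1} from an equidistribution statement, Proposition \ref{P:main}. Theorems \ref{T2} and \ref{T3} are proved in Sections \ref{S5} and \ref{S6}, and the proposition in Section \ref{S7}.

\section{Notation and conventions}\label{S2}

\begin{enumerate}[label=\roman*.]
\item We put $G=\SL_2(\C)$, $H=\SL_2(\R)$, $\Gamma=\SL_2(\Z[i])$ and $X=G/\Gamma$. We identify $g\Gamma$ with the lattice $g\Z[i]^2$. The invariant probability measure is $\mu_X$. Distances in $X$ come from a right invariant metric on $G$.
\item We write $d_n=\left(\begin{smallmatrix}2^{n/2}&0\\0&2^{-n/2}\end{smallmatrix}\right)$, $u_r=\left(\begin{smallmatrix}1&r\\0&1\end{smallmatrix}\right)$ and $\cA_n\varphi(y)=\int_0^1\varphi(d_nu_ry)\,dr$.
\item For $w\in\C^2$, define real numbers $\xi,\eta$ by $w_1\overline{w_2}=\xi(w)+i\eta(w)$. Then $\eta$ is the Hermitian form $(0,i,0)$. Its stabilizer in $G$ is $H$, and its orbit is $\{\Delta=1\}$.
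\item For $y\in X$, let $\hgt(y)=\max\{1,\|w\|^{-1}:0\ne w\in y\}$. Two non-proportional vectors of $y$ satisfy $\|w\|\|w'\|\ge1$. It follows that a fixed ball contains a bounded number of primitive vectors of $y$, uniformly in $y$.
\item For $\varphi\in C_c^\infty(X)$, let $\cS(\varphi)$ be the supremum of $\hgt^{k}|\mathcal D\varphi|$, over $X$ and over monomials $\mathcal D$ of degree at most $k$ in a basis of the Lie algebra. Here $k$ is a large absolute constant. We have $\cS(\varphi^2)\ll\cS(\varphi)^2$ and $\cS(\cA_n\varphi)\ll2^{O(n)}\cS(\varphi)$.
\item The letter $\kappa$ denotes a small positive absolute constant, which may be decreased when needed. We abbreviate $\psi_n=\psi(2^n)$. A dyadic interval of \emph{level} $s$ is a set $I=[r_I,r_I+2^{-s})\subseteq[0,1)$ with $2^sr_I\in\Z$.
\end{enumerate}

\section{Hurwitz continued fractions and rational circles}\label{S3}

Let $p_n/q_n$ be the Hurwitz convergents of $z\notin\Q(i)$.

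\begin{proposition}\label{P:HCF}\leavevmode
\begin{enumerate}[label=(\roman*)]
\item \cite{Hur,DN} The sequence $(|q_n|)$ is increasing and grows at least exponentially.
\item We have $|q_nz-p_n|\le4/|q_{n+1}|$, and $(|q_n||q_nz-p_n|)^{-1}$ differs from $|a_{n+1}|$ by at most $2$.
\item \cite[Lemma 2.2]{HX} If $|q||qz-p|<\frac14$, then $p/q$ is a convergent.
\end{enumerate}
\end{proposition}

Part (ii) follows from $|q_nz-p_n|^{-1}=|q_{n+1}+z_{n+1}q_n|$, where the remainder satisfies $|z_{n+1}|\le1/\sqrt2$.

\subsection{Separation of rational circles}
Distinct $F,F'\in\sF$ satisfy
\begin{equation}\label{E:sep}
\|\widehat F-\widehat{F'}\|\ \ge\ \|\widehat F\|^{-1}\big(\Delta(F)\Delta(F')\big)^{-1/2}.
\end{equation}
If $F'\neq-F$, this follows from $\|F\wedge F'\|\ge1$. If $F'=-F$, it follows from $2\|\widehat F\|^2\ge1$. The sequence $(\Delta_n)$ is non-decreasing. Hence, for an irrational circle and large $N$,
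\begin{equation}\label{E:const}
F_n=F_N\quad\text{for }2\log_2\Delta_N\le n\le N,\qquad\text{and}\qquad
\Delta_N\gg2^N\quad\text{if }F_N\ne F_{N-1}.
\end{equation}

\subsection{Returns to a compact set}
Given $y\in X$, call a dyadic interval $I$ of level $s$ \emph{thick} if $\hgt(d_su_{r_I}y)\le4$.

\begin{lemma}\label{L:thick}
Let $y$ range over a compact subset of $X$, and let $s_0\ge0$ and $J\ge1$ be integers. The thick intervals with level in $[s_0,s_0+2J]$ cover $[0,1)$ up to measure $O(2^{-\kappa J})$.
\end{lemma}

\begin{proof}
If $r$ is not covered, each lattice $d_su_ry$ with $s_0\le s\le s_0+2J$ has a primitive vector of length less than $\frac12$. By item iv of Section \ref{S2}, these are images of a single vector, up to units. At time $s_0+J$ that vector has length less than $2^{-J/2}$. Quantitative non-divergence \cite[Proposition 3.1]{LM} gives
\[
|\{r\in[0,1]:\hgt(d_su_ry)>M\}|\ll M^{-2\kappa}
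\]
uniformly in $s\ge0$, and the lemma follows.
\end{proof}

\subsection{The weights}
For $F\in\sF$, the set $Y_F=\{g\Gamma:\eta\circ g=\widehat F\}$ is an $H$-orbit whose volume is a constant multiple of $V(F)$. By Borel density, every $H$-orbit of finite volume has this form. Let $\mu_F$ be its invariant probability measure. By \cite{MS} (or \cite{EMV}),
\begin{equation}\label{E:MS}
\mu_F\to\mu_X\quad\text{as}\quad\Delta(F)\to\infty.
\end{equation}

Fix a smooth $\chi\ge0$ supported in $(-1,1)$ with $\sum_{n\in\Z}\chi(s-n)=1$. Let $\alpha,\beta:\R\to[0,1]$ be smooth, non-zero and supported in $[-2,2]$. For $0<\delta\le\frac12$, define
\[
\Phi_\delta(w)=\alpha\Big(\frac{\eta(w)}\delta\Big)\beta\Big(\frac{\xi(w)}\delta\Big)\chi(\log_2|w_2|^2),\qquad
\varphi_\delta(y)=\sum_{w\in y\text{ primitive}}\Phi_\delta(w).
\]
On the support of $\Phi_\delta$ we have $\frac12<|w_2|^2<2$ and $|w_1|\le4\delta$. Thus $\varphi_\delta$ is bounded independently of $\delta$ and vanishes where $\hgt>3$. Its first derivatives are $O(\delta^{-1})$, and $\cS(\varphi_\delta)\ll\delta^{-O(1)}$.

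\begin{lemma}\label{L:unfold}
There are absolute constants $c_1,c_2>0$ such that, with $\Delta=\Delta(F)$,
\[
\mu_X(\varphi_\delta)=c_1\delta^2\int\alpha\int\beta,\qquad
\mu_F(\varphi_\delta)=\frac{c_2\,\delta}{V(F)}\Big(\int\beta\Big)\sum_{h\in\Z}\ell_F(h)\,\alpha\Big(\frac h{\delta\sqrt\Delta}\Big).
\]
\end{lemma}

\begin{proof}
Write $w_2=e^{s/2+i\vartheta}$. Lebesgue measure on $\C^2$ is $\frac12\,d\xi\,d\eta\,ds\,d\vartheta$, so the first identity is Siegel's mean value formula.

For the second, let $\widehat F=\eta\circ g$ and let $\Gamma_F$ be the stabilizer of $F$ in $\Gamma$. Sending $v=\gamma\binom10$ to $F\circ\gamma$ matches the $\Gamma_F$-orbits of primitive vectors with $F(v)=h$ with the translation classes in the definition of $\ell_F(h)$. Normalize Haar measure on $H$ as $dx_1\,dx_2\,dt$, where $(x_1,x_2)$ is the first column and $t$ is the coordinate along $u_t$. After unfolding, the orbit of $v$ contributes $\int_{H/H_v}\Phi_\delta(bgv)\,db$, where $H_v$ is the stabilizer of $gv$ in $g\Gamma_Fg^{-1}$. It suffices to show that this integral is the length of the associated closed curve times $\iint\Phi_\delta\,d\xi\,ds$, taken at $\eta=h/\sqrt\Delta$.

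If $h\ne0$, then $H$ acts simply transitively on $\{\eta=h/\sqrt\Delta\}$, and Haar measure becomes $(2|\eta|)^{-1}d\xi\,ds\,d\vartheta$. Integrating in $\vartheta$ gives the factor $\pi/|\eta|$. This is the length of a circle of radius $\sqrt\Delta/(2|h|)$, as required.

If $h=0$, the orbit is $e^{i\vartheta}(\R^2\setminus\{0\})$ for some $\vartheta$. We may move $gv$ to $(e^{i\vartheta},0)$. Then $g\gamma u_m(g\gamma)^{-1}=u_{e^{2i\vartheta}m}$ for $m\in\Z[i]$, so $H_v=u_{l\Z}$, where $l$ is the length of the closed line. The variable $t$ contributes $l$, and $dx_1\,dx_2$ pushes forward to $d\xi\,ds$.
\end{proof}

\begin{lemma}\label{L:w}
Let $F\in\sF$, $\Delta=\Delta(F)$ and $\eps>0$. The terms $o(1)$ below refer to $\Delta\to\infty$.
\begin{enumerate}[label=(\roman*)]
\item If $F$ is isotropic, $\ell_F(0)=\Delta^{1/2+o(1)}$. Otherwise $\ell_F(0)=0$.
\item $V(F)=\Delta^{1+o(1)}$.
\item If $\Delta\ge\Delta_0(\eps)$ and $\Delta^{-1/2+\eps}\le\delta\le1$, then $\omega_F(\delta)\asymp\delta^2$.
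\item For all $F$ and all $\delta$ below an absolute constant, $\omega_F(\delta)\ll\delta$, and either $\omega_F(\delta)=0$ or $\omega_F(\delta)\ge\delta^5$.
\end{enumerate}
\end{lemma}

\begin{proof}
Indefinite integral forms of equal discriminant are equivalent under $\SL_2(\Q(i))$. The group $\mathrm{SU}(F)$ has strong approximation \cite[Theorem 7.12]{PR}. So two such forms are $\Gamma$-equivalent if and only if they are equivalent under $\SL_2(\Z[i]\otimes\Z_p)$ for every prime $p$. By reduction theory, each discriminant has finitely many classes.

(i) A form $(0,B,C)$ has $|B|^2=\Delta$, which leaves $\Delta^{o(1)}$ choices for $B$. Put $e=\gcd(\real B,\imag B)$. The translation class is determined by $C$ modulo $e$, and the closed line has length $\sqrt\Delta/e$. This gives the upper bound. If $F$ is isotropic, it is equivalent to some $(0,B,C)$ with $\gcd(C,e)=1$. Suppose $C'\equiv Ct^2\pmod e$ with $t\in\Z$ coprime to $e$. Then $(0,B,C')$ is locally equivalent to $(0,B,C)$: use a translation at $p\nmid e$, and $\mathrm{diag}(t^{-1},t)$ followed by a translation at $p\mid e$. There are $\gg_\eps e^{1-\eps}$ such residues $C'$, and the lower bound follows.

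(ii), (iii) For $h\ne0$, let $N(h)$ count the residues $B$ modulo $2h$ for which $(h,B,(|B|^2-\Delta)/4h)$ is equivalent to $F$. Then $\ell_F(h)=\pi\sqrt\Delta\,N(h)/|h|$. By the Chinese remainder theorem, $N(h)=\prod_pN_p(h)$, where $N_p$ is the same count over $\Z_p$. Acting by $\mathrm{diag}(t,t^{-1})$ shows that $N_p(h\,t\bar t)=N_p(h)$ for units $t$.

Since $F$ is primitive, it takes a unit value at every $p$. For odd $p$ every unit is a norm, so every primitive form of discriminant $\Delta$ is locally equivalent to $(1,0,-\Delta/4)$. Hence $N_p(h)$ depends only on the power $p^k$ exactly dividing $h$, and it equals $1$ for $k=0$. It is at most the number of solutions of $x^2+y^2\equiv\Delta\pmod{p^k}$, which is at most $(k+1)p^k$. If $p\nmid\Delta$ and $k\ge1$, it equals $p^k(1-(\frac{-1}p)p^{-1})$. At $p=2$ the unit norms form $1+4\Z_2$. So $N_2(h)+N_2(-h)$ depends only on the power $2^k$ exactly dividing $h$. It is $O(2^k)$, and it is positive for $k=0$.

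Therefore, for $h\ge1$,
\[
N(h)+N(-h)=c_F\,h\,m(h),\qquad c_F\asymp1,
\]
where $m\ge0$ is multiplicative, $m(p^k)\ll k+1$, and $m(p^k)=1-(\frac{-1}p)p^{-1}$ for $p\nmid2\Delta$ and $k\geq1$. Write $m=1*m'$. The Euler products give
\[
\sum_d|m'(d)|d^{-1/2}\le\Delta^{o(1)},\qquad
\sigma:=\sum_d\frac{m'(d)}d=\prod_p\Big(1-\frac1p\Big)\sum_{k\ge0}\frac{m(p^k)}{p^k}=\Delta^{o(1)}.
\]
Since $|\lfloor t/d\rfloor-t/d|\le\sqrt{t/d}$, we obtain from this and (i), for all $t>0$,
\begin{equation}\label{E:sum}
\sum_{|h|\le t}\ell_F(h)=\pi c_F\,\sigma\sqrt\Delta\,\Big(t+O\big(\Delta^{o(1)}(1+\sqrt t)\big)\Big).
\end{equation}
Apply \eqref{E:MS} to $\varphi_{1/2}$, with $\alpha=1$ on $[-1,1]$. Lemma \ref{L:unfold} and \eqref{E:sum} give $V(F)\asymp\sigma\Delta$ for large $\Delta$. This proves (ii). Taking $t=\delta\sqrt\Delta\ge\Delta^\eps$ in \eqref{E:sum} proves (iii).

(iv) We have $\omega_F(\delta)\le\delta\,\omega_F(1)\ll\delta$. If $\Delta\ge\delta^{-3}$, then (iii) gives $\omega_F(\delta)\gg\delta^2$. Otherwise $V(F)\ll\delta^{-7/2}$ by (ii), and every non-zero $\ell_F(h)$ in the sum is at least $1$.
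\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S4}

\subsection{Expanding an arc}
Choose $g\in G$ with $f=\eta\circ g$, and put $x=g\Gamma$. The points $z=g^{-1}(-r)$, $0\le r\le1$, form an arc of $\cC\cup\{\infty\}$. We may multiply $g$ on the left by any element of $H$, so countably many such arcs avoiding $\infty$ cover $\cC$. We fix one of them. Implied constants may depend on $g$.

Write $g\binom z1=j\binom{-r}1$, so that $|j|\asymp1$. For $v=(p,q)$, the vector $w=u_rgv$ satisfies
\begin{equation}\label{E:dict}
w_1=(p-qz)/j,\qquad w_2=jq+O(|p-qz|),\qquad\eta(w)=f(v).
\end{equation}
Consider vectors $v\to\infty$ with $w_1\to0$. Along them $|w_1w_2|\sim|q||qz-p|$. Moreover, there is an integer $n_0=n_0(g)$ such that eventually
\begin{equation}\label{E:time}
\chi(\log_2|w_2|^2-n)\ne0\quad\Longrightarrow\quad\psi_{n+n_0}\le\psi(|q|^2)\le\psi_{n-n_0}.
\end{equation}

For $D\ge1$, put
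\[
T(D)=\max\{\log_2(1/\|\widehat F-f\|):F\in\sF,\ \Delta(F)\le D\}\in\R\cup\{\infty\}.
\]
This tends to $\infty$ with $D$. The next result, proved in Section \ref{S7}, says that the expanding arc changes its distribution only near time $T(D)$.

\begin{proposition}\label{P:main}
There are absolute constants $K_1,K_2\ge1$ with the following property. Let $R\ge R_0(g)$, and put $D=R^{K_1}$, $W=K_2\log_2R$, $T=T(D)$. Let $\varphi\in C_c^\infty(X)$.
\begin{enumerate}[label=(\roman*)]
\item If $W\le n\le T-W$, then $F_n$ is the unique form attaining $T$, and
\[|\cA_n\varphi(x)-\mu_{F_n}(\varphi)|\le\cS(\varphi)/R.\]
\item If $n\ge T+W$, then $\Delta_n>D$, and
\[|\cA_n\varphi(x)-\mu_X(\varphi)|\le\cS(\varphi)/R.\]
\end{enumerate}
\end{proposition}

Let $\Lambda(z)$ be the lower limit in Theorem \ref{T1}. Fix $0<\eps<\frac1{10}$ and put $\tau=1+\eps$. We prove two assertions.
\begin{enumerate}[label=\Alph*.]
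\item If $\sum\omega_{F_n}(\tau^3\psi_n)<\infty$, then $\Lambda\ge1$ almost everywhere.
\item If $\sum\omega_{F_n}(\psi_n)=\infty$, then $\Lambda\le\tau^3$ almost everywhere.
\end{enumerate}
Applying them to $c\psi$ and letting $\eps\to0$ gives the theorem. In both proofs we take $\mathbf 1_{[-1,1]}\le\alpha\le\mathbf 1_{[-\tau,\tau]}$. For A we take $\beta=\alpha$, and for B we take $\beta$ supported in $[-\eps,\eps]$. Implied constants may also depend on these choices.

\subsection{Regular times}
Put $\delta_k=\tau^{-k}$ and $I_k=\{n\in\N:\delta_{k+1}<\psi_n\le\delta_k\}$. Each $I_k$ is a finite interval of integers. We discard finitely many $n$, so that $k$ is always large. With constants $C_1$ and $C_2\ge3$ chosen in Lemma \ref{L:cond}, set
\[
L_k=\lceil C_1\log_2(1/\delta_k)\rceil,\qquad R_k=\delta_k^{-C_2}.
\]
Let $W_k,T_k$ correspond to $R_k$ in Proposition \ref{P:main}, and put $M_k=W_k+5L_k$. We omit the index $k$ when it is determined by $n\in I_k$.

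Call $n\in I_k$ \emph{regular} if $|n-T_k|\ge M_k$ and all integers within distance $M_k$ of $n$ lie in $I_k$. Only $O(k)$ elements of $I_k$ are irregular. Hence
\begin{equation}\label{E:irr}
\sum_{n\text{ irregular}}\psi_{n-n_0}\ll\sum_k(k+n_0)\tau^{-k}<\infty.
\end{equation}
For regular $n$, define
\[
Z_n(r)=\varphi_\delta(d_nu_rx),\qquad
m_n=\begin{cases}\mu_{F_n}(\varphi_\delta)&\text{if }n<T,\\ \mu_X(\varphi_\delta)&\text{if }n>T.\end{cases}
\]
In the second case $\Delta_n>\delta^{-3}$. So Lemmas \ref{L:unfold} and \ref{L:w}(iii) give, in both cases,
\begin{equation}\label{E:mn}
\omega_{F_n}(\delta)\ll m_n\ll\omega_{F_n}(\tau\delta).
\end{equation}

We write $\E$ for integration over $r\in[0,1]$, and $\cB_s$ for the algebra generated by the dyadic intervals of level $s$. Put $\overline Z_n=\E[Z_n\mid\cB_{n-2L}]$.

\begin{lemma}\label{L:cond}
For suitable $C_1,C_2$ and all regular $n$, we have $2^{-L}\le\delta^7$ and $\E|\overline Z_n-m_n|\le\delta^6$.
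\end{lemma}

\begin{proof}
Let $\mu$ be $\mu_X$ or any $\mu_F$. There is a uniform rate of mixing
\begin{equation}\label{E:mix}
\Big|\int\varphi(by)\varphi'(y)\,d\mu(y)-\mu(\varphi)\mu(\varphi')\Big|\ll\|b\|^{-\kappa}\cS_\mu(\varphi)\cS_\mu(\varphi')\qquad(b\in H),
\end{equation}
where $\cS_\mu\ll\cS$ is an $L^2(\mu)$ Sobolev norm of fixed order along $H$. The uniformity in $F$ holds because $\Gamma_F$ is a congruence subgroup of $\mathrm{SU}(F)$, by the theorems of Selberg and Jacquet--Langlands; see \cite{EMV}.

Now let $\mu$ be the measure defining $m_n$, and put $\Theta=\cA_L\varphi_\delta$. Then
\[
\Theta(d_{n-L}u_rx)=\int_0^1Z_n(r+2^{L-n}t)\,dt.
\]
The averages of this function and of $Z_n$ over an interval of length $2^{2L-n}$ differ by $O(2^{-L})$. By Cauchy--Schwarz,
\[
\E|\overline Z_n-m_n|\le\big(\cA_{n-L}[(\Theta-m_n)^2](x)\big)^{1/2}+O(2^{-L}).
\]
Expanding the square and using \eqref{E:mix} with $b=u_{2^L(t-t')}$ gives
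\[
\mu\big((\Theta-m_n)^2\big)\ll2^{-\kappa L}\cS(\varphi_\delta)^2.
\]
Choose $C_1\ge7$ so that the left side is at most $\delta^{14}$. Then choose $C_2$ so that $\cS(\Theta)$ and $\cS(\Theta^2)$ are at most $\delta^{14}R$. Proposition \ref{P:main} applies to $\Theta$ and $\Theta^2$ at time $n-L$, with the same measure $\mu$. It yields $\E|\overline Z_n-m_n|\ll\delta^7$.
\end{proof}

\begin{lemma}\label{L:local}
Fix $\delta\le\frac12$, and write $Z_n(r)=\varphi_\delta(d_nu_rx)$ for all $n$.
\begin{enumerate}[label=(\roman*)]
\item $\int_JZ_n\ll\delta|J|$ for every interval $J\subset\R$ with $|J|\ge2^{-n}$.
\item $\E[Z_sZ_n]\ll\delta(\E Z_s+2^{-s})$ whenever $n\ge s+10$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) It suffices to show $\int_0^1\varphi_\delta(u_ty)\,dt\ll\delta$ for all $y\in X$. Only boundedly many primitive $w\in y$ contribute. Each does so on a set of length $O(\delta)$, because $\xi(u_tw)=\xi(w)+t|w_2|^2$.

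(ii) Suppose first that $2^{n-s}<1/\delta$. If $\Phi_\delta(w)\ne0$, then $\|d_{n-s}w\|\le6\cdot2^{(s-n)/2}<\frac13$. Hence $Z_sZ_n=0$.

Suppose now that $2^{n-s}\ge1/\delta$. Neither $\eta$ nor $w_2$ is changed by $u_r$. So $Z_s$ is a sum of bumps $c_v\beta((r-r_v)/\rho_v)$ with $c_v\ge0$ and $\rho_v\asymp\delta2^{-s}\ge2^{-n}$. By (i), the integral of $Z_n$ against a bump is $O(\delta)$ times the integral of the bump. The bumps meeting $[0,1]$ have total integral at most $\E Z_s+O(2^{-s})$.
\end{proof}

\subsection{Proof of Assertion A}
We claim that $\E Z_n\ll\omega_{F_n}(\tau^2\delta)$ for regular $n$. If the right side is positive, it is at least $\delta^5$, and the claim follows from Lemma \ref{L:cond} and \eqref{E:mn}. If it is zero, then $n\le T-M$. A vector $v$ contributing to $Z_n$ on $[0,1]$ would have $\|v\|^2\ll2^n$ and $|f(v)|\le\tau\delta$. It would follow that
\[
|\widehat F_n(v)|\le\tau\delta+O(2^{n-T})\le\tau^2\delta,
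\]
so $\omega_{F_n}(\tau^2\delta)>0$. Thus $Z_n=0$ on $[0,1]$, and the claim holds.

For irregular $n$, put $Z_n(r)=\varphi_{\psi_{n-n_0}}(d_nu_rx)$. The claim, the inequality $\delta\le\tau\psi_n$, Lemma \ref{L:local}(i) and \eqref{E:irr} give $\sum_n\E Z_n<\infty$. So $\sum_nZ_n$ is finite almost everywhere.

If $\Lambda(z)<1$, infinitely many primitive $v$ satisfy $|w_1w_2|\le\psi(|q|^2)$. By \eqref{E:time}, each large such $v$ contributes $\sum_n\chi(\log_2|w_2|^2-n)=1$ to $\sum_nZ_n(r)$. This can happen only on a null set.\qed

\subsection{Proof of Assertion B}
Let $\cN$ be the set of regular $n$ with $\omega_{F_n}(\delta)>0$. By \eqref{E:irr}, \eqref{E:mn} and Lemma \ref{L:w}(iv), we have $\sum_{n\in\cN}m_n=\infty$, and $m_n\gg\delta^5$ on $\cN$. Lemma \ref{L:cond} therefore gives
\begin{equation}\label{E:o}
\E|\overline Z_n-m_n|=o(m_n)\qquad(n\in\cN).
\end{equation}
Put $U_n=Z_n-\overline Z_n$, so that $\E|U_n|\ll m_n$. We claim that
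\begin{equation}\label{E:cov}
\sum_{s\in\cN,\ s\le n}|\E[U_sU_n]|\ll m_n\qquad(n\in\cN).
\end{equation}
Below, $\delta$ and $L$ are those of $n$.

If $s\le n-4L$, then $U_s$ varies by $O(\delta^{-1}2^{s-n+2L})$ on each atom of $\cB_{n-2L}$, while $U_n$ has mean zero there. These $s$ contribute $O(\delta^{-1}2^{-2L}m_n)$ in total.

If $n-4L<s\le n$, then $s$ lies in the same $I_k$ as $n$ and on the same side of $T$. Hence $m_s=m_n$, and also $2^{-s}\le\delta^7$. For $n-s<10$, boundedness gives $|\E[U_sU_n]|\ll m_n$. For the other $s$, Lemma \ref{L:local} gives $\overline Z_s,\overline Z_n\ll\delta$ and $\E[Z_sZ_n]\ll\delta m_n$, so $|\E[U_sU_n]|\ll\delta m_n$. Since $L\delta\ll1$, this proves \eqref{E:cov}.

By \eqref{E:o} and \eqref{E:cov}, the ratio of the partial sums of $Z_n$ and of $m_n$ over $\cN$ tends to $1$ in $L^1$. Hence $\sum_{n\in\cN}Z_n=\infty$ almost everywhere. If $Z_n(r)\ne0$ for a large $n\in\cN$, then by \eqref{E:time} some primitive $v$ with $|q|^2\asymp2^n$ satisfies
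\[
|w_1w_2|\le(\tau+\eps)\delta\le\tau^3\psi_{n+n_0}\le\tau^3\psi(|q|^2).
\]
Therefore $\Lambda\le\tau^3$ almost everywhere. This completes the proof of Theorem \ref{T1}.\qed

\section{First application: typical circles}\label{S5}

\subsection{From approximation to partial quotients}

\begin{lemma}\label{L:levy}
On any circle, almost every point satisfies $\log|q_n|\asymp n$ for large $n$.
\end{lemma}

\begin{proof}
The lower bound is Proposition \ref{P:HCF}(i). For the upper bound, work on an arc as in Section \ref{S4}. Let $s_1<s_2<\cdots$ be the levels of the intervals containing $r$ that are thick for $x$. Apply Lemma \ref{L:thick} with $s_0=1$ at the point $d_su_{r_I}x$ of each thick interval $I$. It shows that $s_{l+1}-s_l$ has a uniformly exponential tail, conditionally on the $l$th thick interval. The strong law for martingale differences gives $s_l=O(l)$ almost surely.

Given a large $s=s_l$, choose $n$ with $|q_n|^2\le2^s<|q_{n+1}|^2$. By \eqref{E:dict} and Proposition \ref{P:HCF}(ii),
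\[
1\ll\Big\|d_su_rg\binom{p_n}{q_n}\Big\|\ll\frac{2^{s/2}}{|q_{n+1}|}+\frac{|q_n|}{2^{s/2}}.
\]
So $|q_n|^2\asymp2^s$ or $|q_{n+1}|^2\asymp2^s$. Each convergent arises in this way from boundedly many $s$. Hence there are $\gg l$ convergents with $\log|q_n|\ll l$.
\end{proof}

Put $\Psi(t)=1/\psi(2^t)$. By Lemma \ref{L:levy} and Proposition \ref{P:HCF}, for almost every $z\in\cC$ there is $K\in\N$ such that, for every $\psi$,
\begin{equation}\label{E:KB}
|a_n|\ge3\Psi(Kn)\text{ i.o.}\ \Longrightarrow\ z\text{ is $\psi$-approximable}\ \Longrightarrow\ |a_n|\ge\tfrac12\Psi(n/K)\text{ i.o.}
\end{equation}
Here ``i.o.'' means for infinitely many $n$. The convergence of $\sum\Psi(n)^{-2}$ is unaffected when $\Psi(t)$ is replaced by $c\Psi(c't)$. Since there are countably many $K$, we obtain the following.

\begin{lemma}\label{L:KB}
A circle satisfies {\rm(K)} for all $\psi$ if and only if it satisfies {\rm(B)} for all $\Psi$.
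\end{lemma}

\subsection{Proof of Theorem \ref{T2}}
Suppose $\lambda(\cC)<1$. Choose $\eps>0$ with $\sum\Delta_n^{-1+2\eps}<\infty$. Let $c>0$ and let $n$ be large. If $c\psi_n\ge\Delta_n^{-1/2+\eps}$, then $\omega_{F_n}(c\psi_n)\asymp(c\psi_n)^2$ by Lemma \ref{L:w}(iii). Otherwise both quantities are $O(\Delta_n^{-1+2\eps})$, because $\omega_F$ is non-decreasing. So the series in Theorem \ref{T1} converges if and only if $\sum\psi_n^2$ does, for every $c$. This gives (K).

Suppose $\lambda(\cC)>1$. By \eqref{E:const}, there are $\eps>0$ and forms $F^{(j)}$ with large discriminants $D_j$ such that $D_{j+1}\ge D_j^2$ and
\[
F_n=F^{(j)}\qquad\text{for}\qquad2\log_2D_j\le n\le N_j:=\lfloor D_j^{1+4\eps}\rfloor.
\]
We may assume that either all or none of these forms are isotropic. We define $\psi_n$ to be constant on each block $N_{j-1}<n\le N_j$, and extend $\psi$ as a step function.

\textbf{Isotropic case.} Put $\psi_n=D_j^{-1/2-3\eps}$. Then $\sum\psi_n^2\ll\sum D_j^{-2\eps}<\infty$. By Lemma \ref{L:w}(i) and (ii), for every $c>0$ the $j$th block contributes at least $D_j^{\eps-o(1)}$ to $\sum\omega_{F_n}(c\psi_n)$. So $\Lambda=0$ almost everywhere, and the convergence half of (K) fails.

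\textbf{Anisotropic case.} Let $h_j\ge1$ be the minimum of $|F^{(j)}|$ on non-zero vectors of $\Z[i]^2$. By Lemma \ref{L:w}(iii), $h_j\le D_j^{1/4}$. Put $\psi_n=h_jD_j^{-1/2}$. This is non-increasing, it tends to $0$, and $\sum\psi_n^2=\infty$.

For $c<1$, the only non-zero terms $\omega_{F_n}(c\psi_n)$ in the $j$th block have $n<2\log_2D_j$. They contribute $O(D_j^{-1/4}\log D_j)$, so the series converges. For $c=1$, each of the remaining terms is at least $\pi/V(F^{(j)})=D_j^{-1+o(1)}$, so the series diverges. Hence $\Lambda=1$ almost everywhere, and the divergence half of (K) fails for $\psi/2$.\qed

\begin{example}\label{Ex}
The line $\real(z)=x$, with $x$ irrational, has $f=(0,1,-x)$. If $n$ is large and $\Delta_n\le n^{O(1)}$, integrality forces $F_n=(0,s,-r)$. Then $r/s$ is a convergent $r_k/s_k$ of $x$, with $\Delta_n=s_k^2$ and $2^n\le2s_ks_{k+1}$. Conversely, $\Delta_n\le s_k^2$ whenever $2^n\le s_{k+1}$. This proves \eqref{E:line}. These forms are isotropic, so $\lambda_0=\lambda$.

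The anisotropic case occurs on circles $|z|^2=x$. It suffices that, for infinitely many $k$, we have $s_{k+1}\ge\exp(s_k^3)$ and $r_ks_k$ is not a sum of two squares.
\end{example}

\section{Second application: growth of partial quotients}\label{S6}

\begin{proof}[Proof of Theorem \ref{T3}]
Put $\lambda_0=\lambda_0(\cC)$ and $b_0=\max\{\frac12,1-\frac1{2\lambda_0}\}$. By Theorem \ref{T1} and \eqref{E:KB}, it suffices to show that, for every $c>0$, the series $\sum\omega_{F_n}(cn^{-b})$ converges when $b>b_0$ and diverges when $0<b<b_0$.

For $0<\eps<1$ and small $\delta$, we have
\begin{equation}\label{E:up}
\omega_F(\delta)\ll_\eps\delta^{2-\eps}+\delta\,\ell_F(0)/V(F).
\end{equation}
Indeed, terms with $h\ne0$ occur only if $\delta\ge\Delta(F)^{-1/2}$. In that case Lemma \ref{L:w}(iii) gives $\omega_F(\delta)\le\delta^\eps\omega_F(\delta^{1-\eps})\ll\delta^{2-\eps}$. The last term of \eqref{E:up} vanishes unless $F$ is isotropic, and then $\ell_F(0)/V(F)=\Delta(F)^{-1/2+o(1)}$. Convergence for $b>b_0$ now follows from the definition of $\lambda_0$.

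Let $b<\frac12$. Since $\cC$ is irrational, $F_N\ne F_{N-1}$ for infinitely many $N$. By \eqref{E:const}, $\Delta_n\gg2^N$ for $N\le n\le2N$. By Lemma \ref{L:w}(iii), these $n$ contribute $\gg N^{1-2b}$, so the series diverges.

Let $b<1-\frac1{2\lambda_0}$. There are infinitely many $N$ with $F_N$ isotropic and $\Delta_N\le N^{1/\lambda_0+o(1)}$. By \eqref{E:const}, $F_n=F_N$ for $N/2\le n\le N$. For these $n$, the terms with $h=0$ contribute at least $N^{1-b-1/(2\lambda_0)-o(1)}$, so the series diverges again.

Finally, the partial quotients of $x$ can be chosen so that \eqref{E:line} takes any value in $[0,\infty]$. The last assertion follows from Example \ref{Ex}.
\end{proof}

\section{Proof of Proposition \ref{P:main}}\label{S7}

We use the following case of the effective equidistribution theorem.

\begin{theorem}[{\cite[Theorem 1.1]{LMW}}]\label{T:LMW}
There are $A,\kappa>0$ with the following property. Let $y$ lie in a compact set $\Omega\subset X$, let $Q\ge Q_0(\Omega)$, and let $2^m\ge Q^A$. Then at least one of the following holds.
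\begin{enumerate}[label=\arabic*.]
\item $|\cA_m\varphi(y)-\mu_X(\varphi)|\ll\cS(\varphi)Q^{-\kappa}$ for all $\varphi\in C_c^\infty(X)$.
\item The point $y$ is within distance $Q^Am^A2^{-m}$ of an $H$-orbit of volume at most $Q$.
\end{enumerate}
\end{theorem}

Put $Q=R^{2/\kappa}$ and $D=Q^2$; this defines $K_1$. By Lemma \ref{L:w}(ii), for large $R$ every orbit of volume at most $Q$ is some $Y_{F'}$ with $\Delta(F')\le D$. Let $F$ be a form attaining $T=T(D)$. The constant $K_2$ will be chosen large in terms of the other absolute constants.

\subsection{Before the transition}
Let $W\le n\le T-W$. Both $\widehat F$ and $\widehat F_n$ are within $2^{-n}$ of $f$, and both discriminants are at most $D$. By \eqref{E:sep}, $F_n=F$.

The map $g'\mapsto\eta\circ g'$ is a submersion onto $\{\Delta=1\}$. Hence $x=g_1y$ with $y\in Y_F$ and $\|g_1-1\|\ll2^{-T}$. Conjugation by $d_nu_r$ expands by a factor $O(2^n)$, so
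\[
|\cA_n\varphi(x)-\cA_n\varphi(y)|\ll2^{-W}\cS(\varphi).
\]

We estimate $\cA_n\varphi(y)$ by Margulis's thickening argument. Put $\rho=R^{-2}$. Take a smooth probability measure $\nu$ on $H$ that is a product in the coordinates $bu_r$. Here $b$ is lower triangular and within $\rho$ of the identity, and the density of $r$ is within $\rho$ of $\mathbf 1_{[0,1]}$ in $L^1$. Conjugation by $d_n$ does not expand $b$, so
\[
\cA_n\varphi(y)=\int_H\varphi(d_nb'y)\,d\nu(b')+O(\rho\,\cS(\varphi)).
\]
Since $\hgt(y)\ll1$, we can choose $\nu$ so that its image on $Y_F$ has a density, with respect to $\mu_F$, of Sobolev norm $O(V(F)\rho^{-O(1)})$. Also $V(F)\ll D^2$. By \eqref{E:mix},
\[
|\cA_n\varphi(y)-\mu_F(\varphi)|\ll\big(\rho+D^2\rho^{-O(1)}2^{-\kappa n/2}\big)\cS(\varphi).
\]
For large $K_2$, the total error is $O(R^{-2}\cS(\varphi))$. This proves (i).

\subsection{After the transition}
Let $n\ge T+W$. Then $\Delta_n>D$ by the definition of $T$. Applying Theorem \ref{T:LMW} at $x$ would require $n-T\gg\log T$, and $T$ may be arbitrarily large compared with $R$. We therefore restart the flow shortly before time $T$.

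We use the following observation. If $g_*$ is bounded and $g_*\Gamma$ is within a small distance $\rho$ of $Y_{F'}$, then $\eta\circ g_*$ is within $O(\rho)$ of $\widehat{F''}$ for some $F''$ equivalent to $F'$.

Put
\[
J=\lceil(2/\kappa)\log_2R\rceil,\qquad s_0=\lfloor T-2J-\log_2(RD)\rfloor.
\]
Suppose first that $s_0<0$. By the observation, $x$ is at distance $\gg2^{-T}\ge R^{-O(1)}$ from all orbits of volume at most $Q$. For large $K_2$, the second alternative of Theorem \ref{T:LMW} fails for $y=x$ and $m=n$, and we are done.

Suppose now that $s_0\ge0$. Write $\widehat F\circ g^{-1}=\eta+E$ with $E=(E_1,E_2,E_3)$, so that $\|E\|\asymp2^{-T}$. The equation $\Delta(\eta+E)=1$ gives $\imag E_2=O(\|E\|^2)$. Hence the polynomial
\[
E(-r,1)=E_1r^2-\real(E_2)\,r+E_3
\]
has a coefficient of size $\gg2^{-T}$. It follows that the set
\[
\mathcal E=\{r\in[0,1]:|E(-r,1)|<R^{-4}2^{-T}\}
\]
has measure $O(R^{-2})$.

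Consider the intervals that are thick for $x$ and have level in $[s_0,s_0+2J]$. Keep the maximal ones, and discard those contained in $\mathcal E$. The remaining intervals are disjoint, and by Lemma \ref{L:thick} they cover $[0,1)$ up to measure $O(R^{-2})$. For such an interval $I$, of level $s=s(I)$, put $g_I=d_su_{r_I}g$. Then
\begin{equation}\label{E:dec}
\cA_n\varphi(x)=\sum_I|I|\,\cA_{n-s(I)}\varphi(g_I\Gamma)+O(R^{-2}\cS(\varphi)).
\end{equation}

We have $\widehat F\circ g_I^{-1}-\eta=E\circ u_{-r_I}d_{-s}$. Replacing $r_I$ by a point $r\in I\setminus\mathcal E$ changes the norm of this form by a bounded factor, and makes its third coefficient equal to $2^sE(-r,1)$. Hence
\[
R^{-4}2^{s_0-T}\ll\|\widehat F\circ g_I^{-1}-\eta\|\ll2^{s-T}\le(RD)^{-1}.
\]
Since $I$ is thick, there is $\gamma\in\Gamma$ such that $g_*=g_I\gamma$ is bounded. The same two bounds then hold for $\|\widehat F\circ\gamma-\eta\circ g_*\|$. By the upper bound and \eqref{E:sep}, every $F'\in\sF$ other than $F\circ\gamma$ with $\Delta(F')\le D$ satisfies $\|\widehat{F'}-\eta\circ g_*\|\gg1/D$. By the lower bound, $\widehat F\circ\gamma$ itself is at distance at least $R^{-O(1)}$ from $\eta\circ g_*$.

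By the observation, $g_I\Gamma$ is at distance at least $R^{-O(1)}$ from all orbits of volume at most $Q$, with an absolute exponent. As $m=n-s\ge W$, the second alternative of Theorem \ref{T:LMW} fails for large $K_2$. Thus every term in \eqref{E:dec} satisfies
\[
\cA_{n-s}\varphi(g_I\Gamma)=\mu_X(\varphi)+O(R^{-2}\cS(\varphi)).
\]
This proves (ii).\qed

\section{Questions for further studies}

Theorem \ref{T1} applies to each $\psi$ also when $\lambda(\cC)=1$. There the answer involves the prime factors of $\Delta_n$, through the function $m$ in the proof of Lemma \ref{L:w}.

\begin{question}
Is there a single Brjuno-type series whose convergence characterizes the typical circles, including those with $\lambda(\cC)=1$?
\end{question}

The transitions are negligible for length. When $\psi$ decays like a power, they may occupy a positive proportion of the time.

\begin{question}
What is the Hausdorff dimension of the set of $\psi$-approximable points on an arbitrary circle?
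\end{question}

By Liouville's inequality, an irrational circle with algebraic coefficients has $\lambda=0$, so it is typical.

\begin{question}
Does some algebraic point of such a circle have unbounded Hurwitz partial quotients?
\end{question}

\begin{thebibliography}{99}

\bibitem{BBKM} V.~Beresnevich, V.~Bernik, D.~Kleinbock and G.~Margulis. Metric Diophantine approximation: the Khintchine--Groshev theorem for non-degenerate manifolds. \emph{Mosc. Math. J.} 2, 2002.

\bibitem{BGSV} V.~Beresnevich, A.~Ghosh, D.~Simmons and S.~Velani. Diophantine approximation in Kleinian groups: singular, extremal, and bad limit points. \emph{J. Lond. Math. Soc.} 98, 2018.

\bibitem{BG} W.~Bosma and D.~Gruenewald. Complex numbers with bounded partial quotients. \emph{J. Aust. Math. Soc.} 93, 2012.

\bibitem{BGH} Y.~Bugeaud, G.~Gonz\'alez Robert and M.~Hussain. Metrical properties of Hurwitz continued fractions. arXiv:2306.08254.

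\bibitem{CY} S.~Chow and L.~Yang. Effective equidistribution for multiplicative Diophantine approximation on lines. \emph{Invent. Math.} 235, 2024.

\bibitem{DN} S.~G. Dani and A.~Nogueira. Continued fractions for complex numbers and values of binary quadratic forms. \emph{Trans. Amer. Math. Soc.} 366, 2014.

\bibitem{EMV} M.~Einsiedler, G.~Margulis and A.~Venkatesh. Effective equidistribution for closed orbits of semisimple groups on homogeneous spaces. \emph{Invent. Math.} 177, 2009.

\bibitem{EMM} A.~Eskin, G.~Margulis and S.~Mozes. Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture. \emph{Ann. of Math.} 147, 1998.

\bibitem{GGH} F.~Garc\'ia-Ramos, G.~Gonz\'alez Robert and M.~Hussain. Transcendence and normality of complex numbers via Hurwitz continued fractions. arXiv:2310.20029.

\bibitem{HX} Y.~He and Y.~Xiong. Sets of exact approximation order by complex rational numbers. \emph{Math. Z.} 301, 2022.

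\bibitem{Hin} R.~Hines. Badly approximable numbers over imaginary quadratic fields. \emph{Acta Arith.} 190, 2019.

\bibitem{Hua} J.-J. Huang. Extremal affine subspaces and Khintchine--Jarn\'ik type theorems. arXiv:2208.04255.

\bibitem{Hur} A.~Hurwitz. \"Uber die Entwicklung complexer Gr\"ossen in Kettenbr\"uche. \emph{Acta Math.} 11, 1887.

\bibitem{Kle} D.~Kleinbock. Extremal subspaces and their submanifolds. \emph{Geom. Funct. Anal.} 13, 2003.

\bibitem{KM} D.~Kleinbock and G.~Margulis. Logarithm laws for flows on homogeneous spaces. \emph{Invent. Math.} 138, 1999.

\bibitem{LM} E.~Lindenstrauss and A.~Mohammadi. Polynomial effective density in quotients of $\mathbb H^3$ and $\mathbb H^2\times\mathbb H^2$. \emph{Invent. Math.} 231, 2023.

\bibitem{LMW} E.~Lindenstrauss, A.~Mohammadi and Z.~Wang. Effective equidistribution for some one parameter unipotent flows. \emph{Ann. of Math.} 202, 2025; arXiv:2211.11099.

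\bibitem{MS} S.~Mozes and N.~Shah. On the space of ergodic invariant measures of unipotent flows. \emph{Ergodic Theory Dynam. Systems} 15, 1995.

\bibitem{Nog} A.~Nogueira. The Borel--Bernstein theorem for multidimensional continued fractions. \emph{J. Anal. Math.} 85, 2001.

\bibitem{PR} V.~Platonov and A.~Rapinchuk. \emph{Algebraic Groups and Number Theory}. Academic Press, 1994.

\bibitem{Shi} R.~Shi. Pointwise equidistribution for one parameter diagonalizable group action on homogeneous space. \emph{Trans. Amer. Math. Soc.} 373, 2020.

\bibitem{Sul} D.~Sullivan. Disjoint spheres, approximation by imaginary quadratic numbers, and the logarithm law for geodesics. \emph{Acta Math.} 149, 1982.

\end{thebibliography}
\end{document}
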